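# Weak-disorder asymptotics of the Lyapunov exponent for randomly perturbed ergodic Schrödinger operators

Claude

*Autonomous unpublished manuscript*

**Abstract.** We add a small independent random potential $\lambda\xi_n$ to an arbitrary bounded ergodic potential on $\mathbb Z$. At every energy, the Lyapunov exponent is comparable to the value of a deterministic variational problem, and its ratio to $\lambda^2$ has a limit as $\lambda\to0$. We characterize the energies at which this limit is finite and compute it outside a countable set of resonances. At almost every energy where the unperturbed exponent vanishes, the limit is half the mean square of the modulus of the Green function. We also find the eigenvalue statistics at the critical scale, and the spectral transition under critically decaying noise.

**Key words:** Lyapunov exponent, weak disorder, averaging principle, resonances, ergodic Schrödinger operators.

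**AMS subject classification:** 37H15, 47B80, 60F17, 82B44.

## 0. Introduction.

Let $T$ be an invertible ergodic measure-preserving transformation of a standard probability space $(\Omega,\mu)$, and let $v$ be a bounded real measurable function on $\Omega$. Consider the operator

$$(H\psi)(n)=\psi(n+1)+\psi(n-1)+\bigl(v(T^n\omega)+\lambda\xi_n\bigr)\psi(n),\tag{0.1}$$

where the $\xi_n$ are independent, identically distributed and independent of $\omega$, with $\mathbf E\xi_n=0$ and $\mathbf E\xi_n^2=1$. Let $M_N$ be the matrix taking $(\psi(0),\psi(-1))$ to $(\psi(N),\psi(N-1))$ for solutions of $H\psi=E\psi$. The Lyapunov exponent, or inverse localization length, is the almost sure limit

$$L(E,\lambda)=\lim_{N\to\infty}N^{-1}\log\|M_N\|.\tag{0.2}$$

For $v=0$ its behavior at small $\lambda$ is classical. The formula of Thouless and Pastur–Figotin [18] reads

$$\lim_{\lambda\to0}\lambda^{-2}L(E,\lambda)=\frac1{2(4-E^2)},\qquad 0<|E|<2.\tag{0.3}$$

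At $E=0$ a resonance changes the constant ([11], [8], [21]), and at $E=\pm2$ the order becomes $\lambda^{2/3}$ ([8], [20]). There are similar expansions for random polymer models [10]. In all these cases the unperturbed transfer matrices, possibly after grouping the sites, are brought to a normal form by a single change of basis.

For a general background $v$ much less is known. J. You asked how the exponent of a quasi-periodic operator responds to small noise, and in particular whether it is stable (see [5]). Its positivity and regularity for fixed $\lambda>0$ are studied in [6]. If $L(E,0)=0$, stability follows from upper semicontinuity, and the problem is to find the rate. Lower bounds of order $\lambda^2$, for arbitrary bounded sequences of matrices with non-degenerate noise, were obtained in [3]. It is remarked there that the true order may be larger, and that question is left aside. We know of no result giving the order of $L(E,\lambda)$, or an analogue of (0.3), for general ergodic $v$.

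We solve both problems. Theorem 1.1 determines $L(E,\lambda)$ up to a constant factor at every energy. Theorem 1.2 shows that $\lambda^{-2}L(E,\lambda)$ has a limit in $(0,\infty]$ at every energy, and identifies it. In particular, for Lebesgue-almost every $E$ with $L(E,0)=0$,

$$\lim_{\lambda\to0}\lambda^{-2}L(E,\lambda)=\frac12\int_\Omega|G(E+i0,\omega)|^2\,\mu(d\omega),\tag{0.4}$$

where $G(z,\omega)=\langle\delta_0,(H-z)^{-1}\delta_0\rangle$ is taken at $\lambda=0$. We assume no smoothness, mixing or Diophantine condition on the background, and the noise may have atoms.

The mechanism behind (0.4) is the following. In suitable coordinates the unperturbed equation preserves an amplitude and rotates an angle. The noise changes the amplitude slowly, and its effect has to be averaged over the angle. The rotation is a measurable function of $\omega$, so resonance is not an arithmetic condition on a frequency. It means that there is an additional first integral. We show that a change of energy makes this first integral drift, and deduce that only countably many energies are resonant.

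The averaging technique, with test functions and correctors, goes back to [13]; see [9] for multifrequency systems. Our coordinates are the generalized Prüfer variables of [15]. The use of averaged unitary operators to bound an exponent from below comes from [22]. The variational problem extends the description of zero exponents by almost invariant sections in [4].

Throughout, $V$ is a bound for $|E-v|$. The letters $c$, $C$ denote positive constants depending only on $V$ and the law of $\xi_0$, while $C_\lambda$ may also depend on $\lambda$.

## 1. Amplitude and angle. Formulation of the main results.

Let $\mathbb H$ be the upper half-plane with the hyperbolic distance $d$ of curvature $-1$. For $m\in\mathbb H$ and $\zeta\in\mathbb C$ put

$$g(m)=\frac1{2\operatorname{Im}m},\qquad w(m)=\sqrt{g(m)}\,(1,m),\qquad \Lambda(m)\zeta=2\operatorname{Re}\bigl(\zeta\,w(m)\bigr).$$

The real-linear map $\Lambda(m):\mathbb C\to\mathbb R^2$ has determinant $-2$, and

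$$\|\Lambda(m')^{-1}\Lambda(m)\|=e^{d(m,m')/2},\qquad \cosh d(i,m)=|w(m)|^2.\tag{1.1}$$

We describe the real line through $\zeta$ by the angle $\varphi=2\arg\zeta\in\mathbb T=\mathbb R/2\pi\mathbb Z$. Let

$$A_\varepsilon(\omega)=\begin{pmatrix}E-v(\omega)-\varepsilon&-1\\1&0\end{pmatrix},\qquad S_\omega m=\frac1{E-v(\omega)-m},\qquad U_s\zeta=\zeta-is(\zeta+\bar\zeta).$$

The map $S_\omega$ is an isometry of $\mathbb H$, and the $U_s$ form a one-parameter group of shears.

**Lemma 1.1.** *With $k=\arg(E-v(\omega)-m)\in(-\pi,0)$ we have*

$$A_\varepsilon(\omega)\Lambda(m)\zeta=\Lambda(S_\omega m)\bigl(e^{ik}U_{\varepsilon g(m)}\zeta\bigr).\tag{1.2}$$

*On angles, $U_s$ is the flow of the vector field $-X$, where $X=2(1+\cos\varphi)\partial_\varphi$. Uniformly in real $s$,*

$$\log\frac{|U_s\zeta|}{|\zeta|}=-s\sin\varphi+s^2q(\varphi)+O\bigl(s^2\min(|s|,1)\bigr),\qquad q=\tfrac12+\cos\varphi+\tfrac12\cos2\varphi.\tag{1.3}$$

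**Proof.** We have $A_0w(m)=e^{ik}w(S_\omega m)$. The map $A_0^{-1}A_\varepsilon$ is $(x,y)\mapsto(x,y+\varepsilon x)$, which is $U_{\varepsilon g(m)}$ in the coordinate $\zeta$. The shear $U_s$ subtracts $2s$ from $\tan(\varphi/2)$. Finally,

$$|U_s\zeta|^2/|\zeta|^2=1-2s\sin\varphi+2s^2(1+\cos\varphi),$$

and the left side of (1.3) is at most $2|s|$ in absolute value. Taylor's formula gives (1.3). ∎

By a *frame* we mean a measurable map $m:\Omega\to\mathbb H$; we write $g_m(\omega)=g(m(\omega))$. A frame is *invariant* if $m(T\omega)=S_\omega m(\omega)$ almost everywhere. Define

$$K(E,\lambda)=\inf_m\int_\Omega\Bigl[d\bigl(S_\omega m(\omega),m(T\omega)\bigr)+\lambda^2g_m(\omega)^2\Bigr]\mu(d\omega).\tag{1.4}$$

The first term measures the failure of invariance. The second is the variance of the noise as seen in the frame.

**Lemma 1.2.** *Let $m$ be a frame for which the integral in (1.4) is finite. Put $\zeta_N=\Lambda(m(T^N\omega))^{-1}M_N\Lambda(m(\omega))\zeta_0$, where $\zeta_0$ is uniform on the unit circle and independent of everything else. Then*

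$$L(E,\lambda)=\lim_{N\to\infty}N^{-1}\int\mathbf E\log|\zeta_N|\,d\mu.\tag{1.5}$$

*Moreover, $L(E,\lambda)\le CK(E,\lambda)$.*

**Proof.** By (1.1) and (1.2), the conjugated matrices form a cocycle with integrable logarithmic norm. Its exponent is $L(E,\lambda)$, because $N^{-1}d(i,m(T^N\omega))\to0$ in probability. For a matrix $B$ of determinant $1$, the mean of $\log|B\zeta_0|$ differs from $\log\|B\|$ by at most $\log2$. So (1.5) follows from the subadditive ergodic theorem.

The linear term in (1.3), with $s=\lambda\xi_ng_m(T^n\omega)$, has conditional mean zero. Hence the mean increment of $\log|\zeta_n|$ is at most $\int[\frac12d(S_\omega m,m\circ T)+C\lambda^2g_m^2]\,d\mu$. ∎

**Lemma 1.3.** *As $\lambda\downarrow0$, the ratio $\lambda^{-2}K(E,\lambda)$ increases to the minimum of $\int g_m^2\,d\mu$ over invariant frames. The minimum is understood as $\infty$ if there are no such frames.*

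**Proof.** Monotonicity and the upper bound are clear from (1.4). Suppose the limit $K_*$ is finite. Then there are frames $m_j$ and positive numbers $\epsilon_j\to0$ with

$$\int d(S_\omega m_j,m_j\circ T)\,d\mu\le\epsilon_j^2,\qquad\limsup_j\int g_{m_j}^2\,d\mu\le K_*.$$

The formula $P(m)=\frac14\Lambda(m)\Lambda(m)^t$ identifies $\mathbb H$ with the positive symmetric matrices of determinant $1/4$. We have

$$P(m)_{11}=g(m)=P(S_\omega m)_{22},\qquad P(S_\omega m)=A_0P(m)A_0^t,\qquad P(m')\le e^{d(m,m')}P(m).$$

Let $\Omega_j$ be the set of points $T\omega$ with $d(S_\omega m_j(\omega),m_j(T\omega))\le\epsilon_j$. Then $\mu(\Omega_j)\ge1-\epsilon_j$. Put $P_j=1_{\Omega_j}P(m_j)$. Since

$$\operatorname{tr}P_j\le g_{m_j}+e^{\epsilon_j}g_{m_j}\circ T^{-1},$$

the $P_j$ are bounded in $L^2$. Also $A_0P_jA_0^t-P_j\circ T\to0$ in $L^1$. Indeed, on $\Omega_j\cap T^{-1}\Omega_j$ this difference is $O(\epsilon_j\|P_j\|)$, and on the complement we apply the Cauchy–Schwarz inequality.

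A weak $L^2$ limit point $P_*$ therefore satisfies $A_0P_*A_0^t=P_*\circ T$ and $\int(P_*)_{11}^2\,d\mu\le K_*$. For each positive matrix $B$ of determinant $1$ we have $\operatorname{tr}(BP_j)\ge1_{\Omega_j}$, and hence $\operatorname{tr}(BP_*)\ge1$ almost everywhere. Taking a countable dense set of $B$, we get $\det P_*\ge1/4$. Thus $P_*/(2\sqrt{\det P_*})=P(m)$ defines an invariant frame with $\int g_m^2\,d\mu\le K_*$. ∎

We need two conditions on the energy.

**Condition A.** There is an invariant frame $m$ with $g_m\in L^2(\mu)$.

For such a frame put $k(\omega)=\arg(E-v(\omega)-m(\omega))$.

**Condition B.** For every frame as in Condition A, the equation

$$\chi(T\omega)e^{4ik(\omega)}=\chi(\omega)\tag{1.6}$$

has no measurable solution with $|\chi|=1$.

An energy that satisfies A but not B is called *resonant*.

**Theorem 1.1.** *There are $\lambda_0,c,C>0$, depending only on $V$ and the law of $\xi_0$, such that*

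$$cK(E,\lambda)\le L(E,\lambda)\le CK(E,\lambda),\qquad0<\lambda\le\lambda_0.$$

**Theorem 1.2.** *For every real $E$ the limit $\gamma(E)=\lim_{\lambda\downarrow0}\lambda^{-2}L(E,\lambda)$ exists in $(0,\infty]$. Moreover:*

(a) *$\gamma(E)$ is finite if and only if Condition A holds;*

(b) *under Conditions A and B, $\gamma(E)=\frac12\int g_m^2\,d\mu$;*

(c) *the set of resonant energies is at most countable;*

(d) *formula (0.4) holds, as an equality in $(0,\infty]$, for Lebesgue-almost every $E$ with $L(E,0)=0$.*

## 2. Division into blocks. Proof of Theorem 1.1.

By Lemma 1.2, only the lower bound remains. We fix $\omega$ until the last step of the proof.

Call a complex solution $u$ of the unperturbed equation *normalized* if $\operatorname{Im}(\bar u_nu_{n-1})=1/2$. Then $(u_n,u_{n-1})=e^{i\alpha_n}w(m_n)$, where $\alpha_n=\arg u_n$ and $m_n=u_{n-1}/u_n$, and we have $m_{n+1}=S_{T^n\omega}m_n$.

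Write a real solution of the equation with added potential $\varepsilon_n$ in the form

$$(\psi(n),\psi(n-1))=2\operatorname{Re}\bigl(Z_n(u_n,u_{n-1})\bigr).$$

By (1.2),

$$Z_{n+1}=e^{-i\alpha_n}U_{\varepsilon_n|u_n|^2}(e^{i\alpha_n}Z_n)=Z_n-i\varepsilon_n\bigl(|u_n|^2Z_n+\bar u_n^2\bar Z_n\bigr).\tag{2.1}$$

Thus $Z$ is a first integral of the unperturbed equation. We put $\theta_n=2\arg Z_n$, lifted to $\mathbb R$ along the flows in (2.1).

For an interval $I\subset\mathbb Z$ with at least two sites, let

$$Q(I)=\min_u\sum_{n\in I}|u_n|^4,$$

the minimum being over normalized solutions. It is attained, since two consecutive values determine $u$. The solutions $u\cosh t+e^{ia}\bar u\sinh t$ are normalized for all real $t$ and $a$. Differentiating at $t=0$, we find that a minimizer satisfies

$$\sum_{n\in I}|u_n|^4e^{2i\alpha_n}=0.\tag{2.2}$$

An interval of two sites has $Q=1/2$. Adding a site multiplies $Q$ by at most $C_1=1+(V+1)^4$.

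Let $\beta>0$ be a small number, to be chosen. A *block* is an interval with

$$\beta\le b:=\lambda^2Q(I)\le C_1\beta.$$

On a block we use a minimizing solution and put $s_n=\lambda|u_n|^2$, so that $\sum s_n^2=b$. Let $B$ be the product of the maps (2.1) over the block, with $\varepsilon_n=\lambda\xi_n$. We use the same letter for its action on angles.

**Lemma 2.1.** *Let the angle at the start of a block be $\theta$, and put $a_n=2s_n(1+\cos(\theta+2\alpha_n))$. Then, throughout the block,*

$$\mathbf E\min(|\theta_n-\theta|,1)^2\le Cb,\qquad\mathbf E\Bigl|B\theta-\theta+\sum_{n\in I}a_n\xi_n\Bigr|\le Cb.\tag{2.3}$$

**Proof.** By Lemma 1.1,

$$\theta_{n+1}-\theta_n=-2s_n\xi_n\bigl(1+\cos(\theta_n+2\alpha_n)\bigr)+O(s_n^2\xi_n^2).$$

The main terms are martingale differences of total variance at most $16b$. The errors have total $L^1$ norm at most $Cb$. Since $\min(|x+y|,1)^2\le2x^2+2|y|$, the first estimate follows. By that estimate, replacing $\theta_n$ by $\theta$ in the main terms changes their sum by a martingale of variance at most $Cb^2$. This gives the second. ∎

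**Lemma 2.2.** *For every sufficiently small $\beta$ there are $\delta,\lambda_0>0$ with the following property. If $\lambda\le\lambda_0$, then for every block, every $\theta$ and every arc $J$ of length $\delta$,*

$$\mathbf P\{B\theta\in J\}\le1/4.$$

**Proof.** The Kolmogorov–Rogozin inequality ([19], Chapter III) gives, for $a_n\ge0$ and $r>0$,

$$\sup_x\mathbf P\Bigl\{\Bigl|\sum a_n\xi_n-x\Bigr|\le r\Bigr\}\le C_2\,r\Bigl(\sum\min(a_n,r)^2\Bigr)^{-1/2},\tag{2.4}$$

where $C_2$ depends only on the law of $\xi_0$. Fix an integer $l\ge64C_2^2$, and put

$$R=2(V+1)^{4l},\qquad r=\frac{\sqrt b}{R\sqrt l}.$$

Choose $\lambda_0$ with $\lambda_0^2C_1^{2l}<\beta$. Then every block has at least $2l$ sites.

We claim that $\sum\min(a_n,r)^2\ge lr^2$. By (2.2), $\sum a_ns_n=2b$, and therefore $\sum a_n^2\ge4b$. If $\max a_n\le Rr$, then $\min(a_n,r)\ge a_n/R$, and the claim follows.

Suppose instead that $\max a_n>Rr$. We have $a_n=\lambda\psi(n)^2$, where $\psi(n)=2\operatorname{Re}(e^{i\theta/2}u_n)$ solves the unperturbed equation. The length of $(\psi(n),\psi(n-1))$ changes by a factor of at most $V+1$ at each step. Take $2l$ consecutive sites of the block containing a maximum of $a_n$, and split them into $l$ consecutive pairs. Each pair contains a site with $a_n\ge R^{-1}\max a>r$. This proves the claim.

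So the right side of (2.4) is at most $1/8$. Let $\delta=\sqrt\beta/(R\sqrt l)\le r$. Suppose that $B\theta\in J$, that the remainder in (2.3) is at most $r/2$, and that $|\sum a_n\xi_n|\le1$. Then $\sum a_n\xi_n$ lies in one fixed real interval of length $2r$. Hence

$$\mathbf P\{B\theta\in J\}\le\tfrac18+Cb/r+16b\le\tfrac18+CR\sqrt{lb}+16b.$$

As $R$ and $l$ do not depend on $\beta$, this is at most $1/4$ for small $\beta$. ∎

For a matrix $B$ of determinant $1$ define

$$\Gamma(B)f(\theta)=f(B^{-1}\theta)\,|(B^{-1})'(\theta)|^{1/2}.$$

This is a unitary representation on $L^2(\mathbb T)$, where $\mathbb T$ carries normalized Lebesgue measure.

**Lemma 2.3.** *If $\beta$ is sufficiently small, then $\|\mathbf E\,\Gamma(B)\|\le e^{-c\beta}$ for every block.*

**Proof.** Let $\|f\|=1$ and $B_n^t=e^{-i\alpha_n}U_te^{i\alpha_n}$. Starting with $f$ at the first site of the block, define $f_{n+1}=\mathbf E\,\Gamma(B_n^{s_n\xi_n})f_n$. If $\xi,\xi'$ are independent copies of $\xi_0$, then

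$$D_n:=\|f_n\|^2-\|f_{n+1}\|^2=\tfrac12\,\mathbf E\bigl\|\Gamma(B_n^{s_n(\xi-\xi')})f_n-f_n\bigr\|^2.\tag{2.5}$$

We must show that $\sum D_n\ge cb$, and may assume $\sum D_n\le b$.

Let $B_{<n}$ be the product of the steps preceding $n$. By Jensen's inequality, $|f_n|^2\le\mathbf E|\Gamma(B_{<n})f|^2$ pointwise, and the difference has integral at most $b$. Put $\rho=\int e^{i\theta}|f|^2$. The first estimate in (2.3) now gives

$$\int\bigl(1+\cos(\theta+2\alpha_n)\bigr)|f_n|^2\ge1+\operatorname{Re}(\rho e^{2i\alpha_n})-C\sqrt b.\tag{2.6}$$

Consider the smooth periodic function $\Phi(\varphi)=2\arg(1+he^{i\varphi})$, with $h=9/10$. We have $|\Phi|\le\pi$ and

$$\Phi'=1-\frac{1-h^2}{1+2h\cos\varphi+h^2}.$$

The denominator is at least $2h(1+\cos\varphi)$, so $X\Phi\ge2(1+\cos\varphi)-\frac14$. Put $\Phi_n(\theta)=\Phi(\theta+2\alpha_n)$. Taylor's formula and (2.6) yield

$$2\pi\|\Gamma(B_n^t)f_n-f_n\|\ge\Bigl|\int(\Phi_n\circ B_n^t-\Phi_n)|f_n|^2\Bigr|\ge2|t|\Bigl(\tfrac78+\operatorname{Re}(\rho e^{2i\alpha_n})-C\sqrt b-C|t|\Bigr).$$

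Restrict the expectation in (2.5) to an event $c\le|\xi-\xi'|\le C$ of positive probability. Since $s_n\le\sqrt b$, for small $\beta$ we obtain

$$\sqrt{D_n}\ge c\,s_n\bigl(\tfrac12+\operatorname{Re}(\rho e^{2i\alpha_n})\bigr).$$

This is trivially true when the right side is negative. Multiply by $s_n$ and sum. By (2.2), $\sum s_n\sqrt{D_n}\ge cb/2$, and the Cauchy–Schwarz inequality finishes the proof. ∎

**Proof of Theorem 1.1.** Fix $\beta,\delta,\lambda_0$ as in Lemmas 2.2 and 2.3. Going from left to right, divide $\{0,\dots,N-1\}$ into blocks $I_1,\dots,I_p$, ending each block as soon as $\lambda^2Q\ge\beta$. There may be a final interval with $\lambda^2Q<\beta$, or with just one site.

On each of these intervals use a minimizing solution; on a single site take $m=i$. This defines points $m_n(\omega)$, $0\le n<N$, which we choose measurably. By (1.1), $d(i,m_n)\le C_\lambda$.

Let $d_j$ be the distance $d(S_{T^n\omega}m_n,m_{n+1})$ at the junction of $I_j$ and $I_{j+1}$. Inside each interval this distance is zero. Therefore

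$$W_N(\omega):=\sum_{n<N-1}d(S_{T^n\omega}m_n,m_{n+1})+\lambda^2\sum_{n<N}g(m_n)^2\le\sum_{j<p}d_j+Cp+C_\lambda.\tag{2.7}$$

Apart from factors of norm at most $C_\lambda$ at the two ends, $M_N$ is a product $\tilde M$ in which the independent matrices of the intervals alternate with non-random changes of coordinates. The change $h_j$ between $I_j$ and $I_{j+1}$ has determinant $1$ and norm $e^{d_j/2}$.

We bound $\mathbf E\log\|M_N\|$ from below in two ways. First, $\Gamma(\tilde M)1\ge\|\tilde M\|^{-1}$ pointwise. Lemma 2.3 and independence give

$$\mathbf E\|\tilde M\|^{-1}\le\langle\mathbf E\,\Gamma(\tilde M)1,1\rangle\le e^{-cp}.$$

By Jensen's inequality,

$$\mathbf E\log\|M_N\|\ge cp-C_\lambda.\tag{2.8}$$

Second, follow a single vector. By (1.3), each interval changes the expected logarithm of its length by at least $-C$. Let $J_j$ be the arc of length $\delta$ centered at the direction most contracted by $h_j$. The map $h_j$ changes the logarithm of the length by at least $d_j/2-C$ outside $J_j$, and by at least $-d_j/2$ inside it. Lemma 2.2, applied conditionally on the preceding blocks, gives

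$$\mathbf E\log\|M_N\|\ge\tfrac14\sum_{j<p}d_j-Cp-C_\lambda.\tag{2.9}$$

Together, (2.7)–(2.9) imply

$$W_N(\omega)\le C\,\mathbf E\log\|M_N\|+C_\lambda.\tag{2.10}$$

It remains to turn the points $m_n$ into a frame. The barycenter of $N$ points of $\mathbb H$ is the point minimizing the sum of squared distances to them. It commutes with isometries and satisfies Jensen's inequality for geodesically convex functions. The distance between two barycenters is at most the mean distance between matched points ([24], Section 6).

Let $m(\omega)$ be the barycenter of the points $m_n(T^{-n}\omega)$, $0\le n<N$. The function $g^2$ is geodesically convex, because $-\log\operatorname{Im}m$ is a Busemann function. To compare $S_\omega m(\omega)$ with $m(T\omega)$, match the index $n$ with $n+1$ modulo $N$. The pair $(N-1,0)$ contributes at most $C_\lambda$. By invariance of $\mu$,

$$K(E,\lambda)\le N^{-1}\Bigl(\int W_N\,d\mu+C_\lambda\Bigr).$$

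Using (2.10) and letting $N\to\infty$, we get $K(E,\lambda)\le CL(E,\lambda)$. ∎

## 3. Averaging over the angle. Proof of Theorem 1.2.

By Theorem 1.1 and Lemma 1.3, the lower limit of $\lambda^{-2}L(E,\lambda)$ is always positive, and it is infinite if Condition A fails. From now on let $m$ be a frame as in Condition A, and write $g=g_m$.

The unperturbed motion on $\Omega\times\mathbb T$ is

$$\hat T(\omega,\varphi)=(T\omega,\varphi+2k(\omega)).$$

The perturbed motion is the Markov chain whose step is $U_{\lambda\xi g(\omega)}$ followed by $\hat T$.

Let $\mathcal M$ be the space of probability measures on $\Omega\times\mathbb T$ with first marginal $\mu$. We give it the topology of convergence against functions in $L^1(\mu;C(\mathbb T))$. It is compact and metrizable.

Start the chain from the product of $\mu$ and the uniform measure. Let $\Pi_\lambda\in\mathcal M$ be the average of its distributions at the first $N(\lambda)$ times. We take $N(\lambda)\ge\lambda^{-3}$ so large that the error in (1.5) is at most $\lambda^3$. By dominated convergence,

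$$\int\mathbf E\bigl[\xi_0^2g^2\min(\lambda|\xi_0|g,1)\bigr]d\mu\to0.\tag{3.1}$$

Hence (1.3) gives

$$\lambda^{-2}L(E,\lambda)=\int g(\omega)^2q(\varphi)\,d\Pi_\lambda+o(1).\tag{3.2}$$

**Lemma 3.1.** *Every limit point $\Pi$ of $\Pi_\lambda$ is $\hat T$-invariant. If $F\circ\hat T=F$, and $F$ is bounded together with its first three derivatives in $\varphi$, then*

$$\int g^2X^2F\,d\Pi=0.\tag{3.3}$$

**Proof.** For any bounded $F$, telescoping gives

$$\int\bigl[\mathbf E\,(F\circ\hat T)(\omega,U_{\lambda\xi_0g}\varphi)-F(\omega,\varphi)\bigr]d\Pi_\lambda=O(\lambda^3).$$

For $F$ continuous in $\varphi$, letting $\lambda\to0$ proves invariance. If $F\circ\hat T=F$, then by Taylor's formula and (3.1) the integrand is $\frac12\lambda^2g^2X^2F+o(\lambda^2)$ in $L^1(\mu;C(\mathbb T))$. Divide by $\lambda^2$ to obtain (3.3). ∎

Consider the integers $j$ for which $\hat T$ has a first integral $\chi(\omega)e^{ij\varphi}$ with $|\chi|=1$. They form a group $r\mathbb Z$, $r\ge0$. Equation (1.6) is solvable exactly when $r=1$ or $r=2$.

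**Lemma 3.2.** *The integral $\int g^2q\,d\Pi$ is the same for all limit points $\Pi$. If $r\notin\{1,2\}$, it equals $\frac12\int g^2d\mu$.*

**Proof.** Let $p_j(\omega)$ be the conditional mean of $e^{ij\varphi}$ under $\Pi$. Invariance gives $p_j(T\omega)=e^{2ijk(\omega)}p_j(\omega)$. By ergodicity, $|p_j|$ is constant. If it is nonzero, then $\bar p_je^{ij\varphi}/|p_j|$ is a first integral. So $p_j=0$ for $j\notin r\mathbb Z$. For $r\notin\{1,2\}$ we get $p_1=p_2=0$, which proves the assertion.

Let $r\in\{1,2\}$, and write the corresponding first integral as $e^{i\vartheta}=\chi(\omega)e^{ir\varphi}$. By ergodicity, $\chi^lp_{lr}$ is constant for each $l$. Comparing Fourier coefficients, we see that $\Pi$ has the following form. The variables $\omega$ and $\vartheta$ are independent, and given both, $\varphi$ is uniform among the $r$ solutions of $\chi e^{ir\varphi}=e^{i\vartheta}$. It suffices to show that the law $\pi_*$ of $\vartheta$ is unique.

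Apply (3.3) to $F=f(\vartheta)$, with $f$ smooth. We get

$$\int\bigl(a(\vartheta)f''+b(\vartheta)f'\bigr)\,d\pi_*=0.\tag{3.4}$$

Here $a$ and $b$ are the averages, over $\omega$ and the $r$ solutions $\varphi$, of

$$4r^2g^2(1+\cos\varphi)^2\qquad\text{and}\qquad-4rg^2(1+\cos\varphi)\sin\varphi.$$

They are trigonometric polynomials that do not depend on $\Pi$.

The coefficient $a$ is strictly positive. For $r=2$ the two solutions are antipodal, so they cannot both equal $\pi$. For $r=1$, a zero of $a$ would mean that the set $\{\varphi=\pi\}$ is invariant. That is impossible because $k\in(-\pi,0)$.

Thus (3.4) is the stationary equation of a non-degenerate diffusion on the circle with smooth coefficients. It has exactly one probability solution. ∎

With (3.2), this proves the existence of $\gamma(E)$, and parts (a) and (b). The next lemma is part (c).

**Lemma 3.3.** *The set of resonant energies is at most countable.*

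**Proof.** For each resonant $E$ choose a frame and a solution $\chi$ of (1.6). For each $\omega$, the equation $\chi(\omega)e^{2i\varphi}=1$ selects two lines in $\mathbb R^2$. Give each of them mass $1/2$. This defines a measure $\Pi^E$ on $\Omega\times\mathbb{RP}^1$, with marginal $\mu$, that is invariant under the unperturbed motion at energy $E$.

Suppose there are uncountably many resonant energies. The pairs $(E,\Pi^E)$ lie in a separable metric space, so one of them is a limit of others. We thus have resonant $E_j\to E$, with $E_j\ne E$ and $\Pi^{E_j}\to\Pi^E$.

Use the frame chosen at $E$. By (1.2), the motion at energy $E_j$ is $U_{(E-E_j)g}$ followed by $\hat T$. The function $F=\operatorname{Im}(\chi e^{2i\varphi})$ is $\hat T$-invariant, so invariance of $\Pi^{E_j}$ gives

$$\int\frac{F(\omega,U_{(E-E_j)g}\varphi)-F(\omega,\varphi)}{E_j-E}\,d\Pi^{E_j}=0.$$

The quotient tends to $gXF$ in $L^1(\mu;C(\mathbb T))$. Hence $\int gXF\,d\Pi^E=0$.

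On the support of $\Pi^E$, however, $XF=4(1+\cos\varphi)$. Its mean over two antipodal points is $4$. So the integral equals $4\int g\,d\mu>0$, a contradiction. ∎

For part (d) we use Kotani's theory (see [7]). For $\operatorname{Im}z>0$ let $m_+(z,\omega)=-u_1/u_0$, where $u$ is the unperturbed solution that is square summable at $+\infty$. For Lebesgue-almost every $E$ with $L(E,0)=0$, and almost every $\omega$, the limit $m_+(E+i0,\omega)$ exists and belongs to $\mathbb H$, and

$$G(E+i0,\omega)=\frac{i}{2\operatorname{Im}m_+(E+i0,\omega)}.$$

The frame $m=E-v+m_+$ is the boundary value of $u_{-1}/u_0$. It is therefore invariant, and $g_m=|G|$.

If $g_m\in L^2$, then (0.4) follows from (b) and (c). Suppose $g_m\notin L^2$. By ergodicity, any other invariant frame $m'$ is at a constant hyperbolic distance from $m$. So $g_{m'}$ is comparable to $g_m$, Condition A fails, and both sides of (0.4) are infinite. This proves Theorem 1.2. ∎

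## 4. Examples and related problems.

**4.0.** The quantity $K$ does not involve the law of the noise. So for any background, Bernoulli and Gaussian noise of the same small variance produce comparable exponents, uniformly on bounded sets of energies. Also, $K$ increases with $\lambda$ while $K/\lambda^2$ decreases. Consequently

$$cL(E,\lambda')\le L(E,\lambda)\le C(\lambda/\lambda')^2L(E,\lambda'),\qquad0<\lambda'\le\lambda\le\lambda_0.$$

Let us recover the classical results, taking $\Omega$ to be a point and $v=0$. For $|E|<2$ the invariant frame has $g=(4-E^2)^{-1/2}$, and only $E=0$ is resonant. This gives (0.3). At $E=0$, equation (3.4) gives a density of $\varphi$ proportional to $(1+\cos^2\varphi)^{-1/2}$, and $\gamma(0)=0.1142\ldots$, as in [8].

At $E=2$ we have $2\sinh\frac12d(m,Sm)=|m-1|^2/\operatorname{Im}m$. So $K$ is comparable to $\min_{y>0}(y+\lambda^2y^{-2})$, which is of order $\lambda^{2/3}$.

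**4.1.** Let $T$ be an irrational rotation of the circle and let $v$ be analytic. By [1], for almost every $E$ with $L(E,0)=0$ the cocycle is analytically conjugate to a cocycle of rotations. Hence $g$ is bounded, and the limit (0.4) is finite. This applies to almost every point of the spectrum of the subcritical almost Mathieu operator, for every irrational frequency.

**4.2.** We turn to eigenvalue statistics. Assume Conditions A and B. Let $u$ be the normalized solution with $(u_0,u_{-1})=w(m(\omega))$. Then $|u_n|^2=g_n:=g(T^n\omega)$ and $\alpha_{n+1}-\alpha_n=k(T^n\omega)$. For averages of the squares of such solutions at almost every energy, compare [2].

**Lemma 4.1.** *Let $f\in L^1(\mu)$ and $j\in\{1,2\}$. For almost every $\omega$, every sequence with $\varphi_{n+1}-\varphi_n-2k(T^n\omega)\to0$ satisfies*

$$N^{-1}\sum_{n\le N}f(T^n\omega)e^{ij\varphi_n}\to0.$$

**Proof.** By Condition B, the unitary operator $\chi\mapsto e^{2ijk}\chi\circ T$ has no nonzero fixed vector. So for every $\epsilon>0$ there is a bounded corrector $\chi$ with

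$$f=\chi-e^{2ijk}\chi\circ T+f_1,\qquad\|f_1\|_1<\epsilon.$$

The contribution of the corrector telescopes, up to terms that tend to zero. By the ergodic theorem, the contribution of $f_1$ has upper limit at most $\epsilon$ in absolute value. Let $\epsilon\to0$ along a sequence. ∎

Let $\mathcal B$ and $\mathcal W$ be independent standard real and complex Brownian motions, with $\mathbf E|\mathcal W_t|^2=t$. Consider the equations

$$d\phi^y=y\,dt+d\mathcal B+\operatorname{Re}(e^{-i\phi^y}d\mathcal W),\qquad\phi^y(0)=0.\tag{4.1}$$

By [16], for $t>0$ the function $y\mapsto\phi^y(t)$ is almost surely analytic and strictly increasing. Moreover, the family $\phi^{y-a}(t)+at$ has the same law as $\phi^y(t)$. The point process

$$\mathrm{Sch}_\tau=\{y:\phi^{y/\tau}(\tau)\in2\pi\mathbb Z\}$$

was obtained there as the limit of the eigenvalues for $v=0$.

**Theorem 4.1.** *Assume Conditions A and B. Let $H_N$ be the restriction of (0.1) to $\{1,\dots,N\}$, with $\lambda=\sigma/\sqrt N$, $\sigma>0$. Put $\bar g=\int g\,d\mu$, and let $\eta_N\in[0,2\pi)$ be $2\alpha_{N+1}$ modulo $2\pi$. Then for almost every $\omega$,*

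$$2\bar gN(\operatorname{spec}H_N-E)+\eta_N\ \Longrightarrow\ \mathrm{Sch}_\tau,\qquad\tau=8\sigma^2\gamma(E).$$

**Proof.** The solution at energy $E+x/N$ with $\psi(0)=0$ is given by (2.1), with $Z_1=i$ and $\varepsilon_n=\sigma\xi_n/\sqrt N-x/N$. The function $\Theta_N(x)=\theta_{N+1}-\theta_1$ is continuous and increasing. The energy is an eigenvalue exactly when $\Theta_N(x)+\eta_N\in2\pi\mathbb Z$.

Put $a^2=\int g^2d\mu$. By the ergodic theorem and Lemma 4.1, the Cesàro means of $g_n$, $g_n^2$, $u_n^2$, $g_nu_n^2$ and $u_n^4$ tend to $\bar g$, $a^2$, $0$, $0$ and $0$. Also $\max_{n\le N}g_n^2=o(N)$. The Lindeberg invariance principle gives

$$N^{-1/2}\sum_{n\le Nt}\xi_n(g_n,\bar u_n^2)\ \Longrightarrow\ a(-\mathcal B_t,\mathcal W_t).$$

These martingales are bounded in $L^2$. The drift terms $N^{-1}\sum_{n\le Nt}(g_n,\bar u_n^2)$ have bounded variation and tend uniformly to $(\bar gt,0)$. Under these conditions, solutions of linear equations converge together with their driving processes ([17], Theorem 5.4). So, jointly for finitely many $x$, the processes $Z_{\lfloor Nt\rfloor+1}$ converge to the solutions of

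$$dZ=ix\bar gZ\,dt+i\sigma a\,(Z\,d\mathcal B-\bar Z\,d\mathcal W),\qquad Z(0)=i.$$

These never vanish. By Itô's formula, $\Theta=2\arg(Z/i)$ satisfies

$$d\Theta=2\bar gx\,dt+2\sigma a\bigl(d\mathcal B+\operatorname{Re}(e^{-i\Theta}d\mathcal W)\bigr).$$

After a change of time, $\Theta_N(x)$ converges to $\phi^{2\bar gx/\tau}(\tau)$, with $\tau=4\sigma^2a^2$. By monotonicity, the convergence in law is locally uniform in $x$. Since the limit is strictly increasing, the level sets converge too. Pass to subsequences along which $\eta_N$ converges, and use the shift property of (4.1). ∎

The same counting has another consequence, which needs only Condition A. At energy $E+\epsilon$ and without noise, each step moves $\theta$ by at most $4|\epsilon|g_n$. So the unperturbed density of states gives $[E-\epsilon,E+\epsilon]$ mass at most $4\epsilon\bar g/\pi$.

A singular measure has infinite symmetric derivative at almost all of its own points. Therefore $\gamma(E)=\infty$ almost everywhere with respect to the singular part of the density of states. This covers operators whose spectrum has measure zero, such as the critical almost Mathieu and Fibonacci operators.

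**4.3.** For $v=0$, noise decaying like $n^{-1/2}$ produces a transition between point and singular continuous spectrum [14]. The function $\gamma$ locates this transition for a general background. The proof follows the plan of [14], with Lemma 4.1 supplying the averaging.

**Theorem 4.2.** *Let $\xi_0$ be bounded and $\lambda>0$. Consider the operator on $\ell^2(\{1,2,\dots\})$ with potential*

$$v(T^n\omega)+\lambda\xi_nn^{-1/2}+\kappa\delta_{n1}.$$

*For almost every $(\omega,\xi)$ and Lebesgue-almost every $\kappa$, its spectral measure is pure point on $\{1/2<\lambda^2\gamma(E)<\infty\}$ and singular continuous on $\{\lambda^2\gamma(E)<1/2\}$.*

**Proof.** Fix $E$ satisfying Conditions A and B, and regard $\kappa$ as a boundary condition. Put $\nu=\lambda^2\gamma(E)$ and $s_n=\lambda g_nn^{-1/2}$. For almost every $\omega$ we have $s_n\to0$ and $\sum_{n\le N}s_n^2\sim2\nu\log N$.

Apply (1.3) to (2.1), with $\varphi_n=\theta_n+2\alpha_n$. The martingales $\sum s_n\xi_n\sin\varphi_n$ and $\sum s_n^2(\xi_n^2-1)q(\varphi_n)$ have quadratic variation $O(\log N)$. So they are $o(\log N)$ almost surely. Lemma 4.1 and partial summation remove the oscillating terms of $q$. Thus, for each fixed nonzero initial condition, almost surely

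$$|Z_n|=n^{\nu+o(1)}.$$

Take two independent solutions $Z,Z'$ and put $y_n=Z_n'/Z_n$. The Wronskian $\operatorname{Im}(\bar Z_nZ_n')$ is constant, so (2.1) gives

$$y_{n+1}-y_n=\mathrm{const}\cdot\xi_ns_ne^{-2i\alpha_n}Z_n^{-2}+O(s_n^2|Z_n|^{-2}).$$

For $0<\epsilon<2\nu$, the series $\sum n^{2\nu-\epsilon}(y_{n+1}-y_n)$ converges almost surely. Indeed, its martingale part has a finite sum of conditional variances, and the rest converges absolutely. Hence $y_n-y_\infty=O(n^{-2\nu+\epsilon})$. The limit $y_\infty$ is real, since $\operatorname{Im}y_n=\mathrm{const}\cdot|Z_n|^{-2}$.

The solution $Z'-y_\infty Z$ therefore has modulus $n^{-\nu+o(1)}$, the lower bound coming from the Wronskian. For any solution,

$$\frac{|Z_n|^2}{g_n+g_{n-1}}\le\psi(n)^2+\psi(n-1)^2\le4(g_n+g_{n-1})|Z_n|^2.$$

By the ergodic theorem, the decaying solution is subordinate: its $\ell^2$ norm on $[1,N]$ is negligible compared with that of any independent solution. It belongs to $\ell^2$ if $\nu>1/2$, and does not if $\nu<1/2$.

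By Theorem 1.2(c) and Fubini's theorem, almost surely this holds for all $E$ with $\gamma(E)<\infty$ outside a Lebesgue null set. The average over $\kappa$ of the spectral measures of $\delta_1$ is Lebesgue measure [23]. So for almost every $\kappa$ that null set has spectral measure zero.

Finally, by [12], the absolutely continuous part gives no mass to the energies with a subordinate solution. The singular part is carried by the energies at which the solution obeying the boundary condition is subordinate. Those with $\nu>1/2$ are eigenvalues, and those with $\nu<1/2$ are not. ∎

**4.4.** Two problems remain outside these results. When Condition A fails, Theorem 1.1 gives the order of $L(E,\lambda)$ but not an asymptotic constant. We have also treated only one channel. On a strip the angle is replaced by an element of a unitary group, and the description of resonances in Section 3 would have to be extended to its representations.
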